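# List edge colouring with Δ + O(log Δ) colours, and a proof of Mohar's (7,2) conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree Δ has list chromatic index at most Δ + O(log Δ). In all previous general bounds the error term was at least a power of Δ. Our bound also holds for the Alon–Tarsi number of the line graph, and hence for online list colouring. By the same algebraic method we prove that every graph of maximum degree at most 3 is (7m,2m)-edge-choosable for every m. This is sharp, and the case m = 1 is the conjecture of Mohar studied by Cranston and West.

## 1. Introduction

Graphs are finite and simple. Multigraphs may have parallel edges but no loops. A graph is *$(a,b)$-edge-choosable* if, from any lists of $a$ colours on its edges, one can choose $b$ colours for each edge so that incident edges receive disjoint sets. The *list chromatic index* $\chi'_\ell$ is the least such $a$ when $b=1$.

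### Previous results

Vizing conjectured that $\chi'_\ell\le\Delta+1$ for every graph. This would follow from the List Edge Colouring Conjecture $\chi'_\ell=\chi'$, which Galvin [8] proved for bipartite multigraphs. The best general upper bounds have been the following.

| Bound on $\chi'_\ell$ | Source |
|---|---|
| $\Delta+o(\Delta)$ | Kahn [14] |
| $\Delta+O(\Delta^{2/3}\sqrt{\log\Delta})$ | Häggkvist and Janssen [11] |
| $\Delta+O(\Delta^{1/2}\log^4\Delta)$ | Molloy and Reed [17] |
| $\Delta+\Delta^{2/5}\,\mathrm{polylog}\,\Delta$ | announced by Molloy [16] |

For degree 3, Mohar conjectured that every cubic graph is $(7,2)$-edge-choosable. A theorem of Tuza and Voigt gives $(8,2)$; see [4]. Cranston and West [4] proved the conjecture for 3-edge-colourable graphs, and for cubic graphs that decompose into a matching, even cycles and independent double-stars.

### New results

For a multigraph $G$, let $P_G=\prod(x_e-x_f)$, with one factor for each unordered pair of distinct edges sharing an end. Let $\mathrm{AT}'(G)$ be the least $k$ such that some monomial with all exponents below $k$ has a nonzero coefficient in $P_G$. This is the Alon–Tarsi number of the line graph, and $\chi'_\ell(G)\le \mathrm{AT}'(G)$ [2]. Logarithms are natural.

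**Theorem 1.** *There is an absolute constant $C$ such that every graph of maximum degree $\Delta\ge2$ satisfies*
$$\chi'_\ell(G)\le \mathrm{AT}'(G)\le\Delta+C\log\Delta .$$
*More generally, let $G$ be a multigraph with maximum degree $\Delta$ and maximum multiplicity $\mu\ge1$, in which every vertex has at most $N$ distinct neighbours, where $N\ge 2$. Then $\mathrm{AT}'(G)\le\Delta+C\mu\log N$.*

**Corollary 2.** *Let $G$ be a graph of maximum degree $\Delta\ge2$, and let $k=\lceil\Delta+C\log\Delta\rceil$. Then:*

1. *the online list chromatic index of $G$ is at most $k$;*
2. *the list total chromatic number of $G$ is at most $k+2$;*
3. *$G$ is $(bk,b)$-edge-choosable for every $b\ge1$.*

Part 1 follows because the Alon–Tarsi number bounds the online choice number [19]. For part 2, colour the vertices greedily first, which removes at most two colours from each edge list. For part 3, replace each edge by $b$ parallel edges.

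**Theorem 3.** *Every graph of maximum degree at most 3 is $(7m,2m)$-edge-choosable, for every $m\ge1$. In particular, Mohar's conjecture is true.*

This is sharp for every $m$. Let $K_4^*$ be $K_4$ with one edge subdivided. It has seven edges and no matching of size three, so giving each edge $2m$ colours requires at least $7m$ colours.

Theorem 1 is an immediate consequence of the next two theorems.

**Theorem 4 (gluing).** *There is an absolute constant $C_0$ such that, if the edges of a multigraph $G$ are partitioned into bipartite multigraphs $B_1,\dots,B_t$, then*
$$\mathrm{AT}'(G)\le\sum_j\Delta(B_j)+C_0t.$$

**Theorem 5 (decomposition).** *The edges of a multigraph as in Theorem 1 can be partitioned into $O(\mu\log N)$ bipartite multigraphs $B_j$ with*
$$\sum_j\Delta(B_j)\le\Delta+O(\mu\log N).$$

For regular spectral expanders of large degree and even order, Ferber, Frederickson, Mao, Yepremyan and Zhu [7] found decompositions into $\log_2\Delta+O(1)$ regular bipartite spanning subgraphs. Theorem 5 needs no expansion.

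**Sources of ideas.** Signed counts of edge colourings go back to Alon and Tarsi [2] and to Ellingham and Goddyn [6]. Forcing the terms of a coefficient by unequal exponents and omitted values is in the spirit of Janssen [13] and of Häggkvist and Janssen [11]. We combine this with a congruence of Glynn [9], which Jafari [12] recently applied to complete graphs. Section 4 adapts the splitting argument that Karingula and Lovett [15] used to simplify the proof of the Komlós conjecture by Guo, Fang and Lu [10].

Sections 2 and 3 prove Theorem 4. Sections 4 and 5 prove Theorem 5. Section 6 proves Theorem 3 and depends only on Section 2.

## 2. Rankings

Let $G$ be a multigraph, and let $E(v)$ be the set of edges at $v$. Suppose that each vertex $v$ has a set $R_v$ of $|E(v)|$ nonnegative integers, called *ranks*. Suppose also that each edge $e$ has an integer *target* $d_e\ge0$.

A *ranking* is a family of bijections $\pi_v:E(v)\to R_v$ such that
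$$\pi_u(e)+\pi_v(e)=d_e\qquad\text{for every edge } e=uv.$$
Fix orders on all the sets $E(v)$ and $R_v$. The *sign* of a ranking is $\prod_v\operatorname{sgn}\pi_v$, and the *signed count* is the sum of the signs of all rankings. Changing the fixed orders multiplies all signs by a common factor $\pm1$.

**Lemma 6.** *If the signed count is nonzero, then $P_G$ has a nonzero monomial in which each $x_e$ has exponent at most $d_e$. Consequently $G$ can be properly edge-coloured from any lists of sizes $d_e+1$.*

*Proof.* The signed count is the coefficient of $\prod_e x_e^{d_e}$ in
$$F=\prod_v\det\big(x_e^{\,\rho}\big)_{e\in E(v),\ \rho\in R_v}.$$
If $e$ and $f$ share an end, then $F$ vanishes when $x_e=x_f$. So $P_G$ divides $F$, which gives the first assertion. The second follows from the first by the Alon–Tarsi theorem [2]. ∎

Let $B$ be a $D$-regular bipartite multigraph with sides $X,Y$. A proper edge colouring $\varphi$ with colour set $[D]$ restricts to a bijection $\varphi_v:E(v)\to[D]$ at each vertex. Put
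$$\Theta(B)=\sum_\varphi\prod_v\operatorname{sgn}\varphi_v .$$

**Observation 7.** *Suppose that all edges of $B$ have the same target $d$, and all vertices have the same rank set $R$, where $R=d-R$. Then the signed count is $\pm\Theta(B)$.*

Indeed, colour each edge by its rank at its end in $X$. This is a bijection from rankings to proper colourings with colour set $R$. At each vertex of $Y$, the ranks differ from the colours by the fixed permutation $\rho\mapsto d-\rho$.

The next lemma is a form of Glynn's theorem [9]. We include a proof.

**Lemma 8.** *If $p$ is prime and $B$ is a $(p-1)$-regular bipartite multigraph, then $\Theta(B)\neq0$.*

*Proof.* Put $D=p-1$ and identify each of $X,Y$ with $[n]$. A perfect matching is then a permutation of $[n]$ and has a sign.

A colouring $\varphi$ with colour classes $M_1,\dots,M_D$ gives two bijections $\alpha,\beta:E(B)\to[n]\times[D]$. For $e=uv$ with $u\in X$, they are $\alpha(e)=(u,\varphi(e))$ and $\beta(e)=(v,\varphi(e))$. Up to factors independent of $\varphi$, their signs are $\prod_{u\in X}\operatorname{sgn}\varphi_u$ and $\prod_{v\in Y}\operatorname{sgn}\varphi_v$. Also $\operatorname{sgn}(\beta\alpha^{-1})=\prod_c\operatorname{sgn}M_c$. Hence $\pm\Theta(B)$ is the coefficient of $\prod_e y_e$ in $(\det A)^{p-1}$, where $A_{uv}=\sum_{e=uv}y_e$.

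Now work over an algebraically closed field of characteristic $p$. For any $n\times n$ matrix $A$, the substitution $z_u\mapsto\sum_vA_{uv}z_v$ preserves the ideal $(z_1^p,\dots,z_n^p)$. The top-degree part of the quotient ring is spanned by $\prod_v z_v^{p-1}$. The substitution acts on it by the scalar
$$H(A)=\Big[\prod_vz_v^{p-1}\Big]\ \prod_u\Big(\sum_vA_{uv}z_v\Big)^{p-1}.$$
Thus $H$ is multiplicative, so it equals 1 on the perfect group $SL_n$. It agrees with $\det^{p-1}$ on diagonal matrices. Therefore $H=\det^{p-1}$ on $GL_n$, and hence as a polynomial.

For $A_{uv}=\sum_{e=uv}y_e$, the coefficient of $\prod_ey_e$ in $H(A)$ is $((p-1)!)^n$. This is nonzero modulo $p$. ∎

## 3. Gluing bipartite pieces

**Proposition 9.** *Let the edges of $G$ be partitioned into bipartite multigraphs $B_1,\dots,B_t$ with $\Delta(B_j)\le p_j-1$, where the $p_j$ are odd primes. Then*
$$\mathrm{AT}'(G)\le k:=\sum_{j=1}^t(p_j-1)+t-1 .$$

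*Proof.* Take two copies of $G$. For each $j$ and $v$, add $p_j-1-\deg_{B_j}(v)$ parallel edges to the $j$th piece, joining the two copies of $v$. The piece stays bipartite, because we may reverse its bipartition in the second copy. Adding edges cannot decrease $\mathrm{AT}'$, since the old polynomial divides the new one. So we may assume that each $B_j$ is spanning and $(p_j-1)$-regular.

Let $n=|V(G)|$, $a_j=(p_j-1)/2$ and $s_j=a_1+\dots+a_j$, with $s_0=0$. Then $B_j$ has $na_j$ edges, and $k=2s_t+t-1$. Give every edge of $B_j$ the target $d_j=k-j$, and put
$$I_j=\{s_{j-1},\dots,s_j-1\},\qquad R_j=I_j\cup(d_j-I_j).$$
The intervals $I_1,\dots,I_t,\ d_t-I_t,\dots,d_1-I_1$ are disjoint and occur in increasing order. Give every vertex the rank set $R_1\cup\dots\cup R_t$.

For example, if $(p_1,p_2)=(5,3)$, then $R_1=\{0,1,5,6\}$ has target 6, and $R_2=\{2,3\}$ has target 5.

**Claim.** *Fix a ranking, and let $i\in I_j$. Then exactly $n$ edges of $B_j$ have rank $i$ at one end and rank $d_j-i$ at the other. In particular, these edges account for all occurrences of both ranks.*

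We use induction on $i$. The claim for smaller values accounts for all occurrences of ranks below $i$. It also accounts for all $na_l$ edges of $B_l$, for every $l<j$.

Consider an edge $e$ with rank $d_j-i$ at one end. None of the edges already accounted for carries this rank. So $e\in B_l$ for some $l\ge j$, and the rank at the other end of $e$ is at least $i$. But that rank equals
$$d_l-(d_j-i)=i-(l-j).$$
Hence $l=j$ and the other rank is $i$. Each rank occurs once at each of the $n$ vertices, so the claim follows.

Thus in every ranking $B_j$ uses exactly the ranks $R_j$ at every vertex. A ranking of $G$ is therefore an independent choice of a ranking of each $B_j$. If edges and ranks are ordered piece by piece, the signs multiply. By Observation 7, the signed count is the integer $\pm\prod_j\Theta(B_j)$, which is nonzero by Lemma 8. All targets are below $k$, so Lemma 6 finishes the proof. ∎

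**Proof of Theorem 4.** By Vinogradov's theorem [21], every sufficiently large odd integer is a sum of three odd primes. So there is a constant $c_0$ such that, for every integer $D\ge0$, there are odd primes $p,p',p''$ with
$$D\le(p-1)+(p'-1)+(p''-1)\le D+c_0.$$
By König's theorem, a bipartite multigraph of maximum degree $D$ is a union of $D$ matchings. It therefore splits into three parts with maximum degrees at most $p-1$, $p'-1$ and $p''-1$. Split each $B_j$ in this way and apply Proposition 9. We may take $C_0=c_0+3$. ∎

## 4. A balancing lemma

We need to round many numbers at once, with an error that does not depend on how many there are. The next lemma adapts the argument of [15] to densities and to off-centre rounding.

Give $\Omega=\mathbb R^d\times\{0,1\}^l\subseteq\mathbb R^{d+l}$ the product of Lebesgue measure and counting measure. Vectors of $\mathbb R^d$ act on $\Omega$ by translation.

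**Lemma 10.** *Let $f$ be a Borel probability density on $\Omega$ with finite first moment and mean $z$. Let $v_1,\dots,v_n\in\mathbb R^d$ satisfy*
$$\|f(\cdot+v_i)-f(\cdot-v_i)\|_1\le\tfrac12,$$
*and let $\rho_1,\dots,\rho_n\in[\frac25,\frac35]$. Then there are $I_i\in\{0,1\}$ with*
$$z+\tfrac23\sum_i(I_i-\rho_i)v_i\in\operatorname{conv}\{f>0\}.$$

*Proof.* We use induction on $n$, for all $l$ simultaneously. The case $n=0$ holds because, in finite dimensions, the mean of a distribution concentrated on a convex set lies in that set.

For $n\ge1$, put $v=v_n$ and define a density on $\Omega\times\{0,1\}$ by
$$f'(x,0)=\tfrac12\max\{f(x+v),f(x-v)\},\qquad f'(x,1)=\tfrac12\min\{f(x+v),f(x-v)\}.$$
Its mean is $(z,\beta)$, where
$$\beta=\tfrac12\Big(1-\tfrac12\|f(\cdot+v)-f(\cdot-v)\|_1\Big)\ge\tfrac38 .$$
Sorting two pairs of reals does not increase the $\ell_1$ distance between them. So $f'$ satisfies the hypothesis for $v_1,\dots,v_{n-1}$.

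By induction there are $I_1,\dots,I_{n-1}$ such that $z'=z+\frac23\sum_{i<n}(I_i-\rho_i)v_i$ satisfies
$$(z',\beta)=\sum_h\lambda_h(x_h,e_h),$$
a convex combination of points at which $f'>0$.

If $e_h=0$, then at least one of $x_h\pm v$ lies in $\{f>0\}$; fix one. If $e_h=1$, then both do, and these indices have total weight $\beta$. Consequently there is a number $a$ with $|a|\le1-\beta$ such that
$$z'+\tau v\in\operatorname{conv}\{f>0\}\qquad\text{for all }\tau\in[a-\beta,a+\beta].$$
This interval lies in $[-1,1]$ and has length at least $\frac34$. The points $-\frac23\rho_n$ and $\frac23(1-\rho_n)$ cut $[-1,1]$ into three intervals, each of length at most $\frac{11}{15}<\frac34$. So one of these two points is an admissible $\tau$, and it determines $I_n$. ∎

**Lemma 11.** *Let $a_1,\dots,a_n$ and $u_1,\dots,u_M$ be vectors in $\mathbb R^d$ of Euclidean norm at most 1. Suppose that each $a_i$ is orthogonal to all but at most $\kappa$ of the $u_j$, where $\kappa\ge2$. For any $\rho_i\in[\frac25,\frac35]$ there are $I_i\in\{0,1\}$ with*
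$$\Big|\Big\langle u_j,\sum_i(I_i-\rho_i)a_i\Big\rangle\Big|=O\big(\sqrt{\log\kappa}\big)\qquad\text{for every }j.$$

*Proof.* Let $R=1+\sqrt{2\log(20\kappa)}$ and $P=\{x:|\langle u_j,x\rangle|\le R\text{ for all }j\}$. Let $W$ be a standard Gaussian vector conditioned to lie in $P$, and let $f$ be its density. Its mean is 0.

Šidák's inequality [20] states that $\gamma(P\cap T)\ge\gamma(P)\gamma(T)$, where $\gamma$ is standard Gaussian measure, $P$ is an intersection of origin-symmetric slabs, and $T$ is another such slab. So for every vector $u$, the variable $|\langle u,W\rangle|$ is stochastically dominated by $|N(0,\|u\|^2)|$.

Put $v_i=a_i/20$ and $h=2v_i$, so that $\|h\|\le\frac1{10}$. If $W+h\notin P$, then $|\langle u_j,W\rangle|>R-1$ for one of the at most $\kappa$ indices $j$ with $\langle u_j,h\rangle\neq0$. If $W+h\in P$, then $f(W+h)/f(W)=\exp(-\langle W,h\rangle-\|h\|^2/2)$. Therefore
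$$\tfrac12\|f(\cdot+h)-f\|_1=\mathbb E\Big(1-\frac{f(W+h)}{f(W)}\Big)_+\le2\kappa e^{-(R-1)^2/2}+\|h\|+\frac{\|h\|^2}2<\frac14 .$$
Lemma 10 now gives $\frac1{30}\sum_i(I_i-\rho_i)a_i\in P$ for some choice of the $I_i$. ∎

## 5. Decomposition into bipartite pieces

For nonnegative edge weights $w$, taken to be zero on non-edges, write
$$\deg_w(v)=\sum_uw_{uv},\qquad q_w(v)=\sum_uw_{uv}^2 .$$
We shall repeatedly remove a bipartite weighting that carries one sixth of the degree. The error at each step is proportional to $q_w/\deg_w$. Since $q_w$ decays faster than $\deg_w$, the errors can be summed geometrically.

We use three standard facts. In the first two, the $\xi_u$ are independent, have mean zero, and satisfy $|\xi_u|\le1$.

* **Hoeffding** (see [1]): $\Pr\big(|\sum c_u\xi_u|>\lambda\|c\|_2\big)\le2e^{-\lambda^2/2}$.
* **Hanson–Wright** (see [18]): if $A$ has zero diagonal and $\lambda\ge1$, then $\Pr\big(|\sum A_{ux}\xi_u\xi_x|>\lambda\|A\|_F\big)\le2e^{-c\lambda}$. Here $\|A\|_F$ is the Frobenius norm and $c>0$ is absolute.
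* **Local lemma** (see [1]): if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d$ of the others, and $ep(d+1)\le1$, then with positive probability none occurs.

**Lemma 12.** *There are absolute constants $C_1\ge1$ and $K\ge12C_1$ with the following property. Let $N\ge2$ and $L=\log N$. Let $w$ assign weights in $[0,1]$ to the edges of a graph of maximum degree at most $N$. Suppose that $\deg_w\le D$ and $q_w\le S$ at every vertex, where*
$$0<D\le N,\qquad S\ge KL,\qquad D^2\ge KSL .$$
*Then there is a weighting $b$ with bipartite support and $0\le b\le w$ such that, at every vertex,*
$$\deg_b\le\frac D6+\frac{C_1SL}D,\qquad \deg_{w-b}\le\frac{5D}6+\frac{C_1SL}D,\qquad q_{w-b}\le\frac45S .$$

*Proof.* Put $\varepsilon=K^{-1/2}$. We take $K$ sufficiently large; all implied constants below are absolute and independent of $K$. The hypotheses give
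$$\sqrt{SL}\le\varepsilon D,\qquad \sqrt{SL}\le\varepsilon S,\qquad 1\le\varepsilon S. \tag{1}$$

**Step 0: making the weights regular.** Take $2N^2$ copies of the weighted graph. For each vertex $v$, join its copies by a $K_{N^2,N^2}$ whose edges have weight $(D-\deg_w(v))/N^2\le1/N$. The new graph has maximum degree at most $N^3$, and it satisfies
$$\deg_w=D,\qquad q_w\le S+1\le2S$$
at every vertex. The conclusions are inherited by subgraphs, so it suffices to prove them for the new graph.

**Step 1: a nearly regular tripartite weighting.** Give the vertices independent uniform colours $\chi(v)\in\{1,2,3\}$. For a vertex $v$ and a colour $i$, put
$$r_v(i)=\sum_{u:\chi(u)=i}w_{uv}-\frac D3,\qquad r'_v(i)=\sum_{u:\chi(u)=i}w_{uv}^2-\frac{q_w(v)}3 .$$
Note that $r_v(1)+r_v(2)+r_v(3)=0$. Let $j,k$ be the colours other than $i$, let $\xi_u=\mathbf 1_{\chi(u)=j}-\mathbf 1_{\chi(u)=k}$, and put
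$$Q_v(i)=\sum_uw_{vu}\,\xi_u\big(r_u(j)-r_u(k)\big)=\sum_{u,x}w_{vu}w_{ux}\,\xi_u\xi_x .$$
The matrix $(w_{vu}w_{ux})_{u,x}$ has zero diagonal. Its squared Frobenius norm is $\sum_uw_{vu}^2q_w(u)\le4S^2$.

By the Hoeffding and Hanson–Wright inequalities, for each $v$ the bounds
$$r_v(i)=O(\sqrt{SL}),\qquad r'_v(i)=O(\sqrt{SL}),\qquad Q_v(i)=O(SL)\qquad(i=1,2,3) \tag{2}$$
hold with probability at least $1-N^{-20}$, for suitable absolute constants. This event depends only on the colours within distance 2 of $v$. It is therefore mutually independent of the corresponding events at all but at most $N^{13}$ other vertices. By the local lemma we can fix a colouring for which (2) holds at every vertex.

Put $t_{uv}=0$ if $\chi(u)=\chi(v)$. If $\chi(v)=i$ and $\chi(u)=j$ are distinct, and $k$ is the third colour, put
$$t_{uv}=w_{uv}\Big(1+\frac{r_v(i)-r_v(k)}D+\frac{r_u(j)-r_u(k)}D\Big).$$
This expression is symmetric in the two ends. By (1) and (2) it equals $(1+O(\varepsilon))w_{uv}$.

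Let $\chi(v)=i$ and write $r=r_v$. Summing over the edges at $v$ gives
$$\deg_t(v)=\frac{2D}3-r(i)+\Big(\frac D3+r(j)\Big)\frac{r(i)-r(k)}D+\Big(\frac D3+r(k)\Big)\frac{r(i)-r(j)}D+\frac{Q_v(i)}D .$$
The terms linear in $r$ cancel, because $r(j)+r(k)=-r(i)$. Hence
$$\deg_t(v)=\frac{2D}3+\frac{Q_v(i)-r(i)^2-2r(j)r(k)}D=\frac{2D}3+O\Big(\frac{SL}D\Big). \tag{3}$$

**Step 2: from three classes to two.** Call the colour classes $X,Y,Z$. Each vertex sends $t$-weight $(1+O(\varepsilon))D/3$ to each of the two other classes. For $v\in X\cup Y$, let $n_v$ be the total $t$-weight of the $X$–$Y$ edges at $v$. For $z\in Z$, put
$$\rho_z=\frac{\sum_{x\in X}t_{zx}}{\deg_t(z)}=\frac12+O(\varepsilon)\in\Big[\frac25,\frac35\Big].$$

We shall choose $I_z\in\{0,1\}$ for each $z\in Z$ and set
$$t'_{zx}=\frac{I_z}{\rho_z}\,t_{zx}\quad(x\in X),\qquad t'_{zy}=\frac{1-I_z}{1-\rho_z}\,t_{zy}\quad(y\in Y).$$
Thus $z$ keeps its edges to only one of $X,Y$, and its weighted degree is unchanged. The degrees on $X\cup Y$ change by the vector
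$$g=\sum_z(I_z-\rho_z)a_z,\qquad\text{where}\quad a_z(x)=\frac{t_{zx}}{\rho_z},\quad a_z(y)=-\frac{t_{zy}}{1-\rho_z}.$$
Define further vectors in $\mathbb R^{X\cup Y}$ by
$$a'_z(u)=w_{zu}^2,\qquad g'=\sum_z(I_z-\rho_z)a'_z,\qquad h_v(u)=\frac{t_{uv}}{n_u}\quad(v\in X\cup Y).$$
We have $\|(a_z,a'_z)\|=O(\sqrt S)$ and $\|h_v\|=O(\sqrt S/D)$.

Apply Lemma 11 to the vectors $(a_z,a'_z)$, after dividing by a common bound $O(\sqrt S)$ on their norms. As the $u_j$, take all coordinate vectors and the normalised vectors $(h_v,0)$. Each $(a_z,a'_z)$ is orthogonal to all but at most $2N^3+N^6$ of these. We obtain a choice of the $I_z$ such that, for all $v\in X\cup Y$,
$$g(v)=O(\sqrt{SL}),\qquad g'(v)=O(\sqrt{SL}),\qquad \langle h_v,g\rangle=O\big(S\sqrt L/D\big). \tag{4}$$

On the $X$–$Y$ edges, set
$$t'_{uv}=t_{uv}\Big(1-\frac{g(u)}{n_u}-\frac{g(v)}{n_v}\Big)=(1+O(\varepsilon))w_{uv}.$$
On edges inside a class, set $t'=0$. For $v\in X\cup Y$ we then have
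$$\deg_{t'}(v)=\deg_t(v)+g(v)-g(v)-\langle h_v,g\rangle .$$
By (3) and (4), $\deg_{t'}=2D/3+O(SL/D)$ at every vertex. The support of $t'$ is bipartite, with sides $X\cup\{z:I_z=0\}$ and $Y\cup\{z:I_z=1\}$.

**Step 3: the remaining weights.** Put $b=t'/4$. Then:

* $b_e=(\frac14+O(\varepsilon))w_e$ on the $X$–$Y$ edges;
* $b_e=(\frac12+O(\varepsilon))w_e$ on the edges kept by vertices of $Z$;
* $b_e=0$ on all other edges.

So $0\le b\le w$. Since $\deg_b=D/6+O(SL/D)$ and $\deg_w=D$, both degree bounds hold with an absolute constant $C_1$.

Fix $v$ and write $q=q_w(v)$. We estimate sums of $w_e^2$ over edges at $v$, using (1), (2) and (4).

If $v\in Z$, its kept edges contribute $q/3+O(\varepsilon S)$. Subtracting $b$ therefore lowers $q$ by $\frac34\cdot\frac q3+O(\varepsilon S)$.

If $v\in X$, its edges to $Y$ contribute $q/3+O(\varepsilon S)$. Its kept edges to $Z$ contribute
$$\sum_zI_zw_{zv}^2=\sum_z\rho_zw_{zv}^2+g'(v)=\frac q6+O(\varepsilon S).$$
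Subtracting $b$ therefore lowers $q$ by
$$\frac7{16}\cdot\frac q3+\frac34\cdot\frac q6+O(\varepsilon S)=\frac{13}{48}q+O(\varepsilon S).$$
The case $v\in Y$ is the same, with $1-I_z$ in place of $I_z$.

In every case $q_{w-b}(v)\le\frac34(S+1)+O(\varepsilon S)\le\frac45S$ once $K$ is large. We also take $K\ge12C_1$. ∎

**Proof of Theorem 5.** Put $L=\log N$. On the underlying simple graph of $G$, let $w_0(uv)$ be the multiplicity of $uv$ divided by $\mu$. Put $D_0=\Delta/\mu\le N$, so that $q_{w_0}\le\deg_{w_0}\le D_0$. Define
$$S_j=\max\{(4/5)^jD_0,\ KL\},\qquad \eta_j=\frac{C_1S_jL}{D_j},\qquad D_{j+1}=\frac56D_j+\eta_j .$$
As long as $D_j^2\ge KS_jL$, apply Lemma 12 to $(w_j,D_j,S_j)$ to obtain $b_j$, and put $w_{j+1}=w_j-b_j$. This maintains $\deg_{w_j}\le D_j$ and $q_{w_j}\le S_j$.

At each such step, $D_j\ge KL\ge1$ and $\eta_j\le D_j/12$. Hence
$$\tfrac56D_j\le D_{j+1}\le\tfrac{11}{12}D_j ,$$
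and the process stops at an index $T=O(L)$. Moreover,
$$\sum_{j<T}\frac{S_j}{D_j}\le\sum_{j\ge0}\Big(\frac{24}{25}\Big)^j+\sum_{j<T}\frac{KL}{D_j}\le25+12=37 .$$
Since $\deg_{b_j}\le D_j/6+\eta_j=D_j-D_{j+1}+2\eta_j$, it follows that
$$\sum_{j<T}\max_v\deg_{b_j}(v)\le D_0+74C_1L. \tag{5}$$
At the stopping index, $D_T^2<KS_TL$ and $S_T\le\max\{D_T,KL\}$. So $D_T<KL$. Put $b_T=w_T$, so that $w_0=b_0+\dots+b_T$.

We now round, by the method of Beck and Fiala [3]. For an edge $e$ of $G$ with ends $u,v$, put $x_{e,j}=b_j(uv)/w_0(uv)$. Then
$$\sum_jx_{e,j}=1,\qquad \sum_{e\in E(v)}x_{e,j}=\mu\deg_{b_j}(v).$$
Call a variable *fractional* if it lies in $(0,1)$, and suppose that $F>0$ variables are fractional. Hold all other variables fixed. Also hold fixed every sum of the first kind, and every sum of the second kind that contains at least five fractional variables.

A sum of the first kind that contains a fractional variable contains at least two. Each variable lies in two sums of the second kind. So we have imposed at most $F/2+2F/5<F$ linear conditions on the fractional variables. We can therefore move them until one reaches 0 or 1. Repeat until all variables are integral. Over the whole process, each sum of the second kind increases by at most 4.

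This partitions the edges of $G$ into multigraphs $B_0,\dots,B_T$ with $\Delta(B_j)\le\mu\max_v\deg_{b_j}(v)+4$. Variables equal to zero never change, so $B_j$ is bipartite for $j<T$. The last part has maximum degree $O(\mu L)$, and we split it greedily into $O(\mu L)$ matchings. Together with (5), this proves Theorem 5, and hence Theorem 1. ∎

## 6. Mohar's conjecture

Fix $m\ge1$. Given a graph $H$, replace each edge by a *bundle* of $2m$ parallel edges, all with the list of the original edge. We apply Lemma 6 to this multigraph.

Let *block $i$* be the set of ranks $\{mi,\dots,mi+m-1\}$. Every rank set below is a union of blocks. To give an edge of $H$ the *label* $d$ means to give every edge in its bundle the target $m(d+1)-1$. A rank in block $i$ at one end is then paired with a rank in block $d-i$ at the other. The corresponding list size is $m(d+1)$.

Permuting the edges of a bundle changes the signs at its two ends equally. This gives the following principle.

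> (∗) If a ranking exists, and the set of ranks on each bundle at each end is the same in all rankings, then the signed count is nonzero.

Let $r$ be a vertex of degree 2 in $H$. Call $(H,r)$ *good* if $2m$ colours can be properly chosen for each edge whenever the edges at $r$ have lists of size $5m$ and all others have lists of size $7m$. We also allow $r$ to be absent. To prove that $(H,r)$ is good, it suffices to obtain a nonzero signed count using labels at most 6, with labels at most 4 at $r$.

**Lemma 13.** *If $r$ is the vertex of degree 2 in $K_4^*$, then $(K_4^*,r)$ is good.*

*Proof.* Let $a,b$ be the neighbours of $r$, and let $x,y$ be the other two vertices. Give $r$ the blocks $0,\dots,3$, and give the other vertices the blocks $0,\dots,5$. The table lists the labels and the blocks of a ranking.

| Edge | $ra$ | $rb$ | $bx$ | $by$ | $ay$ | $ax$ | $xy$ |
|---|---|---|---|---|---|---|---|
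| Label | 1 | 4 | 5 | 6 | 5 | 6 | 6 |
| Blocks at first end | 0,1 | 2,3 | 0,5 | 3,4 | 4,5 | 2,3 | 1,2 |
| Blocks at second end | 1,0 | 2,1 | 5,0 | 3,2 | 1,0 | 4,3 | 5,4 |

The columns are forced from left to right. Label 1 forces $ra$, and then $rb$ is determined at $r$. Block 0 cannot occur on an edge labelled 6, so it lies on $bx$ at both $b$ and $x$. This forces $bx$, and then $by$.

The blocks now remaining at $a$ are $2,3,4,5$, and those at $y$ are $0,1,4,5$. Only the pairs $(4,1)$ and $(5,0)$ sum to 5, which forces $ay$. The last two columns follow. Now apply (∗). ∎

**Lemma 14.** *Let $H$ be a connected graph whose edges are partitioned into a matching $M$ and a 2-factor $\mathcal C$ with no triangle. Let $r$ be absent, or be a vertex not covered by $M$. Then $(H,r)$ is good.*

*Proof.* By Lemma 13 we may assume that $H\ne K_4^*$.

**Special edges.** We choose two disjoint *special* edges on each odd cycle of $\mathcal C$, avoiding $r$, so that $M$ and the special edges together form a forest.

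Throughout the construction, this forest is a disjoint union of paths. If $u,v,w$ are consecutive on a cycle and meet no special edge yet, then one of $uv,vw$ can be added. This is because three vertices of degree at most 1 cannot lie in the same path component.

If $r$ lies on an odd cycle $rv_1v_2\dots v_{n-1}$, treat that cycle first, and choose $v_1v_2$. If $n\ge7$, add one of $v_3v_4$ and $v_4v_5$. If $n=5$, add $v_3v_4$. This creates a cycle only if $v_1v_3,v_2v_4\in M$, which would mean $H=K_4^*$.

Every other odd cycle has at least five vertices. After one of its edges has been chosen, three consecutive untouched vertices remain. So two edges can be chosen.

**Labels.** Deleting the two special edges from an odd cycle leaves two paths of positive length, one odd and one even. Put $\delta(e)=1$ on one edge of the even path, and $\delta(e)=4$ on the special edges. Put $\delta(e)=3$ on all remaining edges of $\mathcal C$, including those of the even cycles.

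Let $\sigma(v)=1$ if $M$ covers $v$, and $\sigma(v)=0$ otherwise. Give covered vertices the blocks $0,1,2,3,4,6$, and give uncovered vertices the blocks $0,1,2,3$. Label the edges of $M$ with 6, and label each edge $uv$ of $\mathcal C$ with $\delta(uv)+\sigma(u)+\sigma(v)$. All labels are at most 6, and those at $r$ are at most 4.

**The matching is forced.** Edges labelled 6 belong to the forest and have both ends covered by $M$. In any ranking, a rank in block 6 lies on such an edge, and is paired with a rank in block 0 at a covered vertex. By counting, this uses up block 0 at every covered vertex.

So the parallel edges carrying these ranks form a $2m$-regular multigraph on $V(M)$, supported on the forest. On a forest, the degrees determine the edge multiplicities, as one sees by removing leaves. Hence this multigraph consists exactly of the bundles of $M$.

The ranks left for $\mathcal C$ at $v$ are those in the blocks $\sigma(v)+\{0,1,2,3\}$. Subtract $m\sigma(v)$ from them. Each bundle of $M$ contributes a nonzero factor, by (∗). So the signed count is a nonzero multiple of the product of the signed counts of the cycles of $\mathcal C$, each taken with blocks $0,1,2,3$ and labels $\delta$.

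**Even cycles.** All labels are 3. By Observation 7, the count is $\pm\Theta(B)$, where $B$ is the cycle with multiplicity $2m$. In a proper $4m$-edge-colouring of $B$, the odd-numbered bundles share one colour set, and the even-numbered bundles share its complement. List the odd-numbered bundle first at every vertex. After permuting within bundles, all vertices see the same permutation. The number of vertices is even, so every colouring has sign $+1$. Thus the count is nonzero.

**Odd cycles.** The edge with $\delta=1$ must use the blocks $\{0,1\}$ at both ends. Walk around the cycle from this edge. If one bundle arrives at a vertex using the pair of blocks $J$, then the next bundle $e$ leaves using the complementary pair. It arrives at the following vertex using
$$\delta(e)-\big(\{0,1,2,3\}\setminus J\big).$$
The arriving pairs are therefore forced, as follows.

1. Edges labelled 3 preserve $\{0,1\}$.
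2. The first special edge changes $\{0,1\}$ to $\{1,2\}$.
3. Edges labelled 3 interchange $\{1,2\}$ and $\{0,3\}$, so the odd path ends with $\{0,3\}$.
4. The second special edge changes $\{0,3\}$ to $\{2,3\}$.
5. Edges labelled 3 preserve $\{2,3\}$.
6. The edge labelled 1 changes $\{2,3\}$ back to $\{0,1\}$.

The walk closes consistently, so the count is nonzero by (∗). ∎

**Lemma 15.** *Let $H$ be a 2-edge-connected graph with at least one edge and maximum degree at most 3. Let $r$ be any vertex of degree 2, or be absent if there is none. Then $(H,r)$ is good.*

*Proof.* By Edmonds' theorem [5], in a bridgeless cubic multigraph the constant vector $1/3$ is a convex combination of perfect matchings. Every perfect matching meets every 3-edge cut, by parity. So each matching in this combination meets each such cut exactly once. Thus any prescribed edge lies in a perfect matching that meets every 3-edge cut exactly once. Such a matching contains an edge of every triangle that has three edges leaving it.

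If $H$ is cubic, take such a matching and apply Lemma 14.

Suppose that $r$ is the only vertex of degree 2, and let $a,b$ be its neighbours. Replace the path $arb$ by a new edge, obtaining a bridgeless cubic multigraph. Take a matching $M$ as above through an old edge at $a$, choosing the old edge $ab$ if there is one. Then $M$ is a matching of $H$ covering every vertex except $r$.

A triangle of $H$ through $r$ contains $ab\in M$. Any other triangle of $H$ has three edges leaving it in the bridgeless cubic multigraph, so it also meets $M$. Hence Lemma 14 applies.

Finally, suppose that $H$ has at least two vertices of degree 2. Take two copies of $H$, and join each vertex $v$ of degree 2 to its copy $v'$. The result is a bridgeless cubic graph. Take a matching as above containing $rr'$, and delete $rr'$ from both the graph and the matching. Lemma 14 applies to the remaining graph, which is connected and contains $H$. ∎

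**Proof of Theorem 3.** We may assume that $G$ is connected. The components left by deleting its bridges are arranged in a tree. Process them outwards from a root.

When we reach a component $H$, at most one edge meeting it has been coloured, namely the bridge to its parent. If $H$ has edges, that bridge meets $H$ at a vertex $r$ of degree 2 in $H$. Deleting its $2m$ colours leaves lists of size at least $5m$ at $r$. So Lemma 15 colours $H$. It also colours the root component.

Then colour the remaining bridges at $H$ one at a time. Each meets at most two coloured edges, so it has at least $3m$ available colours. ∎

## 7. What remains open

Vizing's bound $\Delta+1$, and even $\Delta+O(1)$, are not proved here. Covering $K_{\Delta+1}$ requires at least $\log_2(\Delta+1)$ bipartite graphs, and Proposition 9 spends one extra colour for each additional piece. So the logarithmic error term is the limit of the argument in its present form.
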